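\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\ind}{\mathbf{1}}

\title[Polynomial ergodic theorems over rings]{Pointwise polynomial ergodic theorems\\ over commutative rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Bourgain's pointwise polynomial ergodic theorem, on $L^p$ for all $1<p<\infty$, over every finitely generated commutative ring, for instance $\ZZ[t]$ and $\FF_q[t_1,\dots,t_m]$. There is no restriction on the characteristic, and the variational estimates behind the theorem are uniform in the coefficients. We also show that over a countable Noetherian ring every F\o lner sequence has a subsequence along which all polynomial averages converge almost everywhere.
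\end{abstract}

\maketitle

\section{Introduction}

Bourgain \cite{B1,B2} proved that for an invertible measure preserving transformation $T$ and an integer polynomial $P$ the averages
$$
N^{-1}\sum_{n=1}^N f\big(T^{P(n)}z\big)
$$
converge almost everywhere whenever $f\in L^p$ and $1<p<\infty$. By the work of Buczolich and Mauldin \cite{BM} this is false for $p=1$. Polynomial averages make sense over any countable commutative ring, and they converge in $L^2$ along every F\o lner sequence (see e.g.\ \cite{DI}, and \cite{AB,BF} for the limits). We address the question of their almost everywhere convergence.

Let $R$ be a countable commutative ring with unit and $M$ an $R$-module. Let $(T^g)_{g\in M}$ be a measure preserving action of $M$ on a $\sigma$-finite measure space $X$. A \emph{polynomial mapping} of degree at most $d$ is a map $\calP:R^k\to M$ of the form $\calP(x)=\sum_{|\gamma|\le d}x^\gamma v_\gamma$ with $v_\gamma\in M$. For a finite set $F\subset R^k$ put
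$$
A^{\calP}_Ff(z)=|F|^{-1}\sum_{x\in F}f\big(T^{\calP(x)}z\big).
$$
If $R$ is generated as a ring by $t_1,\dots,t_m$, let $R_n$ be the additive group spanned by the monomials of degree at most $n$ in the generators.

\begin{maintheorem}\label{thm:A}
Consider either of the following situations.
\begin{enumerate}
\item[(i)] $R=\ZZ[t_1,\dots,t_m]$, and $F_n$ is the set of $x\in R_n^k$ with all coefficients in $[-H_n,H_n]$, where $H_n$ are positive integers such that for some $\varepsilon>0$
\begin{equation}\label{eq:H}
H_n\ge n^{\varepsilon}H_{n-1}\qquad(n\ge2).
\end{equation}
\item[(ii)] $R$ is a ring of positive characteristic generated by $t_1,\dots,t_m$, and $F_n=R_n^k$.
\end{enumerate}
Then for every polynomial mapping $\calP$, every action, and every $f\in L^p(X)$ with $1<p<\infty$, the averages $A^{\calP}_{F_n}f$ converge almost everywhere and in $L^p(X)$.
\end{maintheorem}

Every finitely generated commutative ring is a quotient of some $\ZZ[t_1,\dots,t_m]$. Thus (i) applies to all such rings, the average being taken over the image of $F_n$ with multiplicities. One may take $H_n=n!$. On the other hand, for $H_n=2^n$ the maximal inequality fails already for the squares in $\ZZ[t]$: see Proposition \ref{prop:fail}.

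Lindenstrauss \cite{Lin} showed that every F\o lner sequence in an amenable group has a subsequence along which Birkhoff's theorem holds. Our second result is a polynomial counterpart. It covers in particular all countable fields.

\begin{maintheorem}\label{thm:B}
Let $R$ be a countable commutative Noetherian ring. Every F\o lner sequence in $R^k$ has a subsequence $(F_n)$ for which the conclusion of Theorem \ref{thm:A} holds. The subsequence does not depend on $\calP$, the action, $p$ or $f$.
\end{maintheorem}

Both theorems follow from an estimate for the norm
$$
\calV_\rho(a_n)=\sup_n|a_n|+\sup_{n_0<n_1<\dots}\Big(\sum_j|a_{n_{j+1}}-a_{n_j}|^\rho\Big)^{1/\rho},
$$
which is finite only for convergent sequences.

\begin{maintheorem}\label{thm:C}
Let $1<p<\infty$ and $\rho>\max\{p,p/(p-1)\}$. For the sequences $(F_n)$ of Theorems \ref{thm:A} and \ref{thm:B},
$$
\big\|\calV_\rho\big(A^{\calP}_{F_n}f\big)\big\|_{L^p}\le C\|f\|_{L^p}.
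$$
In the situation of Theorem \ref{thm:A} the constant depends only on $p,\rho,k,d,m,\varepsilon$. In that of Theorem \ref{thm:B} it depends only on $p,\rho,d$.
\end{maintheorem}

Over $\ZZ$ the theory is highly developed. Variational estimates were obtained by Krause \cite{K}, and for polynomial mappings on $\ZZ^k$ by Mirek and Trojan \cite{MT} and by Mirek, Stein and Trojan \cite{MST}. This also covers rings of integers of number fields. Multi-parameter and nilpotent versions are in \cite{HKL,S}. The work closest to ours is that of L\^e and Lott \cite{LL}, who proved the $L^2$ theorem over $\FF_q[t]$ using the Weyl sum estimates of \cite{LLW,CGL}; see also the equidistribution theorem of Bergelson and Leibman \cite{BL}. All these results rest on the circle method in a global field. We know of no earlier pointwise theorem for general polynomials over a ring of Krull dimension two or more. We do not reach the range $\rho>2$ of \cite{MST} when $p\ne2$, and we leave open whether Theorem \ref{thm:B} holds for all countable commutative rings.

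The main new ingredient is an inverse theorem, Theorem \ref{thm:inv}. It says that a polynomial phase whose mean over $F_n$ has size $\delta$ is, on a slightly smaller box, close to a phase which is periodic modulo an ideal of complexity $(\log(1/\delta))^{O(1)}$. The complexity is independent of $n$, although the number of integer variables grows with $n$. The proof uses a recurrence satisfied by all derivatives of the phase, and it needs no separate treatment of small characteristics.

The analytic part is arranged as a criterion on an arbitrary countable abelian group, Theorem \ref{thm:crit}, and it relies on several known ideas. From Mirek and Trojan \cite{MT} we take the division into small scales, handled by a Rademacher--Menshov inequality, and large scales, handled by passing to one common period. For $p<2$ we use Bourgain's moment argument \cite{B2} as presented in \cite{MT}, the $\ell^2$--$\ell^p$ splitting of Ionescu and Wainger \cite{IW}, and the bootstrap of Nagel, Stein and Wainger \cite{NSW}. Our major arc cutoffs are positive kernels; a similar device appears in \cite{S}.

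\subsection{Notation}
We write $\TT=\RR/\ZZ$ and $e(\xi)=e^{2\pi i\xi}$, and $\|\xi\|$ is the distance to the nearest integer. The symbol $\EE$ denotes a uniform average, $\Delta_h\varphi(x)=\varphi(x+h)-\varphi(x)$, and $|x|$ is the largest absolute value of a coordinate of an integer vector. For a multi-index, $|\gamma|$ is the sum of the entries. Constants $C$, and those implied by $\lesssim$, may change from line to line. They may depend on $k,d,m,\varepsilon$ and on the exponents in use. Finally, $\calC_r$ is the set of monic integer polynomials in one variable of degree at most $r$ with coefficients in $[0,2^r]$. Note that $|\calC_r|\le2^{3r^2}$.

\section{Preliminaries}

\subsection{Variational norm}
If the index set is cut into two intervals, then $\calV_\rho$ is at most a constant times the sum of the two restricted norms. For $\rho\ge2$ we have, by \cite[Lemma 1]{MT} (see also \cite{Lew}),
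\begin{equation}\label{eq:RM}
\calV_\rho(a_n:0\le n\le2^l)\lesssim|a_0|+\sum_{i=0}^l\Big(\sum_{0\le j<2^{l-i}}|a_{(j+1)2^i}-a_{j2^i}|^2\Big)^{1/2}.
\end{equation}

\subsection{Lifting}\label{sec:lift}
Let $G$ be a countable abelian group and $\widehat G=\operatorname{Hom}(G,\TT)$. A finitely supported measure $\mu$ on $G$ acts on functions by $\mu f(z)=\sum_g\mu(g)f(z+g)$. Its multiplier is $\hat\mu(\alpha)=\sum_g\mu(g)e(\alpha(g))$. Products of measures are convolutions.

Given $R$, put
$$
\Gamma=\{\gamma\in\ZZ_{\ge0}^k:1\le|\gamma|\le d\},\qquad G=R^\Gamma,\qquad \calQ(x)=(x^\gamma)_{\gamma\in\Gamma}.
$$
For $\alpha=(\alpha_\gamma)\in\widehat G$ let $\varphi_\alpha=\alpha\circ\calQ$. Let $\mu_n$ be the law of $\calQ(x)$ for $x$ uniform in $F_n$, so that $\hat\mu_n(\alpha)=\EE_{x\in F_n}e(\varphi_\alpha(x))$. The mapping $\calP-\calP(0)$ is the composition of $\calQ$ with a homomorphism $G\to M$. By Calder\'on's transference principle \cite{C}, Theorem \ref{thm:C} therefore reduces to
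\begin{equation}\label{eq:goal}
\|\calV_\rho(\mu_nf)\|_p\lesssim\|f\|_p,\qquad f\in\ell^p(G),\quad \rho>\max\{p,p/(p-1)\}.
\end{equation}
Moreover, case (ii) follows from case (i). Indeed, if $R$ has characteristic $N$, take $H_n=N\cdot n!$. The image in $R^k$ of the uniform measure on the box in (i) is then within $O(n^m/n!)$ in $\ell^1$ of the uniform measure on $R_n^k$, and these errors are summable.

\subsection{Fej\'er sequences}
Let $(g_\iota)$ be a countable family in $G$. Let $K_{n,\iota}\in\{1,2,4,\dots\}$ be nondecreasing in $n$ and, for each $n$, equal to $1$ for all but finitely many $\iota$. Let $\nu_n$ be the law of $\sum_\iota(u_\iota-u'_\iota)g_\iota$, where the integers $u_\iota,u_\iota'$ are independent and uniform in $[0,K_{n,\iota})$. We call $(\nu_n)$ a \emph{Fej\'er sequence}. Since $\hat\nu_n$ is a product of normalized Fej\'er kernels, $0\le\hat\nu_n\le1$ and
\begin{equation}\label{eq:F1}
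1-\hat\nu_n(\alpha)\lesssim\sum_{\iota:K_{n,\iota}>1}K_{n,\iota}\|\alpha(g_\iota)\|,\qquad
\hat\nu_n(\alpha)\le\big(2K_{n,\iota}\|\alpha(g_\iota)\|\big)^{-2}\ \text{ for each }\iota.
\end{equation}
If $g-g'=\sum_\iota a_\iota g_\iota$ with $a_\iota\in\ZZ$, then
\begin{equation}\label{eq:F2}
\|\nu_n(\delta_g-\delta_{g'})\|_1\le2\sum_\iota|a_\iota|/K_{n,\iota}.
\end{equation}

\begin{lemma}\label{lem:F}
For $1<p<\infty$, $\rho>2$ and every Fej\'er sequence,
$$
\|\calV_\rho(\nu_nf)\|_p+\Big\|\Big(\sum_n|\nu_{n+1}f-\nu_nf|^2\Big)^{1/2}\Big\|_p\le C_{p,\rho}\|f\|_p.
$$
\end{lemma}

\begin{proof}
Restrict to $n\le N$. For $u$ in the finite box $\prod_\iota[0,K_{N,\iota})$ put $S(u)=\sum u_\iota g_\iota$ and $\tilde f(z,u)=f(z+S(u))$. Let $E_n$ be the conditional expectation in $u$ with respect to the partition into dyadic boxes with sides $K_{n,\iota}$. These partitions are nested, and
$$
\nu_nf(z)=\EE_u\,(E_n\tilde f)(z-S(u),u).
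$$
Apply Minkowski's inequality in $u$, and then the martingale inequalities of Doob, Burkholder and L\'epingle \cite{Lep}.
\end{proof}

\section{Exponential sums}

\subsection{Forms of small rank}
Define
$$
\Psi(X,Y)=\prod_{a,b=1}^d(X^a-Y^b)=\sum_{a,b=0}^L\Psi_{ab}X^aY^b,\qquad L=d^2(d+1)/2.
$$
The only term of degree $L$ in $X$ is $X^L$, and the only term of degree $L$ in $Y$ is $\pm Y^L$. Let $R$ be any commutative ring, $\alpha\in\widehat G$ and $j\ge2$. Regard $\Delta_{x_1}\cdots\Delta_{x_j}\varphi_\alpha(0)$ as a function $B(u,y)$ of two of the variables $x_i$, the others being fixed. Then for every $t\in R$
\begin{equation}\label{eq:rec}
\sum_{a,b}\Psi_{ab}\,B(t^au,t^by)=0.
\end{equation}
Indeed, each coordinate of $\Delta_{x_1}\cdots\Delta_{x_j}\calQ(0)$ is an integer combination of monomials whose degrees $e_1$ in $u$ and $e_2$ in $y$ lie in $[1,d]$. The operation in \eqref{eq:rec} multiplies such a monomial by $\Psi(t^{e_1},t^{e_2})=0$.

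The next lemma is a variant of Kronecker's theorem on Hankel forms of finite rank.

\begin{lemma}\label{lem:K}
Let $U,V$ be $\ZZ[t]$-modules with nondecreasing sequences of subgroups $(U_i)_{i\in\ZZ}$, $(V_i)_{i\in\ZZ}$ such that $tU_{i-1}\subset U_i$ and $tV_{i-1}\subset V_i$. Let $B:U_a\times V_n\to\TT$ be bi-additive and satisfy \eqref{eq:rec} on $U_{a-L}\times V_{n-L}$. Suppose that $\{y:B(\cdot,y)=0\}$ has index at most $2^r$ in $V_n$, where $r\ge1$ is an integer. Then there is $c\in\calC_{Lr}$ such that
$$
B(c(t)u,y)=0\qquad\text{for }u\in U_{a-3Lr},\ y\in V_{n-L^2r}.
$$
\end{lemma}

\begin{proof}
For $u\in U_{a-L}$ and $b\le n$ let $\lambda_b(u)$ be the $L$-tuple of characters $B(t^iu,\cdot)$, $0\le i<L$, restricted to $V_b$. The homomorphism $\lambda_b$ takes at most $2^{Lr}$ values, and its kernel grows as $b$ decreases. Hence $\ker\lambda_b=\ker\lambda_{b-L}$ for some $b\in[n-L^2r,n]$. Put $\lambda=\lambda_b$. If $u\in U_{a-L-1}$ and $\lambda(u)=0$, then \eqref{eq:rec} shows that $B(t^Lu,\cdot)$ vanishes on $V_{b-L}$. Thus $\lambda_{b-L}(tu)=0$, and so $\lambda(tu)=0$.

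In the same way there is $l\in[a-L-Lr,a-L]$ with $\lambda(U_l)=\lambda(U_{l-1})$. Call this group $W$. By the first paragraph, the formula $\tau\lambda(u)=\lambda(tu)$, $u\in U_{l-1}$, defines an endomorphism $\tau$ of $W$. The group $W$ has order at most $2^{Lr}$ and is generated by at most $Lr$ elements. The Cayley--Hamilton theorem, followed by reduction of the lower coefficients modulo $|W|$, gives $c\in\calC_{Lr}$ with $c(\tau)=0$. For $u\in U_{l-Lr}$ we get $\lambda(c(t)u)=c(\tau)\lambda(u)=0$.
\end{proof}

\subsection{Complete sums}
In the rest of this section $R=\ZZ[t_1,\dots,t_m]$. We put $V_n=R_n^k$, with $V_n=0$ for $n<0$. The monomial basis identifies $V_n$ with $\ZZ^{D_n}$, where $D_n\le k(n+1)^m$.

\begin{proposition}\label{prop:T}
Let $s\ge2$ and $q\ge1$. Suppose that $\theta\in\widehat G$ satisfies $q\theta=0$ and
$$
\big|\EE_{x\in V_n/qV_n}e(\varphi_\theta(x))\big|\ge2^{-s}.
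$$
Then for each $t\in\{t_1,\dots,t_m\}$ there is a monic integer polynomial $c$ of degree at most $s^C$ such that
$$
\varphi_\theta(x+c(t)u)=\varphi_\theta(x)\qquad\text{for }x\in V_n,\ u\in V_{n-s^C}.
$$
The constant $C$ does not depend on $q$ or $n$.
\end{proposition}

\begin{proof}
We work modulo $q$, so that all the groups $V_i$ are finite. We may assume that $n$ exceeds a large power of $s$, as otherwise the claim is empty. For a monic $c$ and an integer $a$ with $a+\deg c\le n$ consider the property
\begin{equation}\tag{$P_j$}
\Delta_{c(t)u}\Delta_{x_1}\cdots\Delta_{x_j}\varphi_\theta=0\ \text{ on }V_n\qquad\text{for all }u\in V_a,\ x_1,\dots,x_j\in V_n.
\end{equation}
Property $(P_d)$ holds with $c=1$ and $a=n$, and we need $(P_0)$. It suffices to pass from $(P_j)$ to $(P_{j-1})$ while lowering $a$ by $s^{O(1)}$.

Assume $(P_j)$ with $j\ge1$. Then
$$
B(u,x_2,\dots,x_j)=\Delta_{c(t)u}\Delta_{x_2}\cdots\Delta_{x_j}\varphi_\theta(x)
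$$
is independent of $x\in V_n$, and hence additive in each variable. Apply the Cauchy--Schwarz inequality once along the subgroup $c(t)V_a$ and $j-1$ times along $V_n$. This gives $\EE\,e(B)\ge2^{-2^js}$. If $j=1$, then $B$ is a character with nonzero mean, so $B=0$ as required. If $j\ge2$, averaging in $u$ shows that the following holds with $i=2$ and $r=2^js+1$:
\begin{itemize}
\item[$(*)$] for a proportion at least $2^{1-r}$ of the tuples $(x_i,\dots,x_j)$, the form $B$ vanishes identically in $u,x_2,\dots,x_{i-1}$.
\end{itemize}
We show that $(*)$ for $i\le j$ implies $(*)$ for $i+1$, after replacing $r$ by $Cr^2$, lowering $a$ by $O(r)$, and multiplying $c$ by an element of $\calC_{Lr}$. For $i=j+1$ the statement $(*)$ is $(P_{j-1})$, so this will finish the proof.

For a proportion at least $2^{-r}$ of the tuples $(x_{i+1},\dots,x_j)$, the admissible $x_i$ in $(*)$ form a subgroup of index at most $2^r$. Fix such a tuple. Let $U$ be the direct sum of copies of $(R/qR)^k$ indexed by $w=(x_2,\dots,x_{i-1})$, filtered by degree. Apply Lemma \ref{lem:K} to the form
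$$
\big((u_w)_w,y\big)\mapsto\sum_wB(u_w,w,y,x_{i+1},\dots,x_j).
$$
We obtain $c'\in\calC_{Lr}$ such that, for all $w$,
\begin{equation}\label{eq:van}
B(c'(t)u,w,y,x_{i+1},\dots,x_j)=0\qquad\text{for }u\in V_{a'},\ y\in V_b,
\end{equation}
with $a'=a-3Lr$ and $b=n-L^2r$.

Next we restore the full range of $y$. If $mL\le b<n$, every basis vector of degree $b+1$ has the form $t_h^Ly$ with $y\in V_{b+1-L}$ and $1\le h\le m$. By \eqref{eq:rec} for $t_h$, the value of the form at $(c'(t)u,t_h^Ly)$ is a combination of its values at $(c'(t)t_h^{e_1}u,t_h^{e_2}y)$ with $e_1\le L$ and $e_2<L$. So \eqref{eq:van} for $(a',b)$ implies \eqref{eq:van} for $(a'-L,b+1)$. After $L^2r$ steps we reach $b=n$ and $a'=a-3Lr-L^3r$.

Finally, since $|\calC_{Lr}|\le2^{3L^2r^2}$, a single $c'$ serves a proportion at least $2^{1-Cr^2}$ of the tuples. Replace $(c,a)$ by $(cc',a')$.
\end{proof}

\subsection{Weyl sums in many variables}
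We use Weyl's inequality in the following form \cite[Section 4]{GT}. If $0<\delta\le1/2$ and a real polynomial $\psi(u)=\xi u^d+\dots$ satisfies $|\EE_{1\le u\le N}e(\psi(u))|\ge\delta/2$, then $\|q\xi\|\le\delta^{-C}N^{-d}$ for some $1\le q\le\delta^{-C}$. In the next lemma it is essential that the bound on $q$ is independent of the dimension.

\begin{lemma}\label{lem:W}
Let $\varphi(x)=\sum_{|\iota|\le d}\xi_\iota x^\iota$ be a real polynomial on $\ZZ^D$ such that $|\EE_{|x|\le H}e(\varphi(x))|\ge\delta$, where $0<\delta\le1/2$. Then there is $1\le q\le\delta^{-C}$ with $\|q\xi_\iota\|\le(D/\delta)^CH^{-|\iota|}$ for all $\iota\neq0$. Here $C$ depends only on $d$.
\end{lemma}

\begin{proof}
We induct on $d$, the case $d=0$ being empty. Put $\Lambda=D/\delta$. We may assume that $H$ exceeds a large power of $\Lambda$. Let $\varphi_d$ be the homogeneous part of degree $d$, and let $v\in\ZZ^D$ with $|v|\le\Lambda^{O(1)}$. For a suitable $N=\Lambda^{-O(1)}H$, translating the cube by $uv$ with $1\le u\le N$ changes the average by at most $\delta/2$. Hence $|\EE_{1\le u\le N}e(\varphi(x+uv))|\ge\delta/2$ for some $x$. Thus $\varphi_d(v)$ is within $\Lambda^{O(1)}H^{-d}$ of a rational number with denominator at most $\delta^{-C}$, where $C$ does not depend on the bound for $|v|$.

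Consider the $d$-linear form
$$
B(v_1,\dots,v_d)=\sum_{S\subset\{1,\dots,d\}}(-1)^{d-|S|}\varphi_d\Big(\sum_{i\in S}v_i\Big).
$$
By the above there is an integer $Q=\delta^{-O(1)}$ with the following property. Whenever the $v_i$ have integer coordinates in $[0,Q^2]$, the number $B(v_1,\dots,v_d)$ is within $\eta=\Lambda^{O(1)}H^{-d}$ of a rational $B'(v_1,\dots,v_d)$ with denominator at most $Q$. Since $3\eta<Q^{-3}$, the function $B'$ is additive in each variable within this range. So it extends to a $d$-linear form with values in $\QQ$.

Let $q_0$ be the least common denominator of the values of $B'$ at tuples of basis vectors. We claim that $q_0\le Q$. Each prime power exactly dividing $q_0$ divides the denominator at some basis tuple, and so is at most $Q$. If $q_0>Q$, some product $q'$ of these prime powers lies in $(Q,Q^2]$. Choose $(v_1,\dots,v_d)$ with coordinates in $[0,q')$ which is congruent, modulo each of the prime powers in $q'$, to the corresponding basis tuple. Then $q'$ divides the denominator of $B'(v_1,\dots,v_d)$, a contradiction.

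The values of $B$ at basis tuples are the numbers $\iota!\,\xi_\iota$ with $|\iota|=d$. So $q_1=d!\,q_0$ satisfies $\|q_1\xi_\iota\|\le\Lambda^{O(1)}H^{-d}$ for these $\iota$. Take $H'=\lfloor\Lambda^{-C}H\rfloor$ with $C$ large. For $|y|\le H'$, translation by $q_1y$ changes both the uniform measure on the cube (in $\ell^1$) and the function $e(\varphi_d)$ on the cube (uniformly) by at most $\delta/4$. Therefore, for some $|x|\le H$,
$$
\big|\EE_{|y|\le H'}e\big((\varphi-\varphi_d)(x+q_1y)\big)\big|\ge\delta/2.
$$
By induction there is $q_2\le\delta^{-O(1)}$ such that the nonconstant coefficients of $q_2(\varphi-\varphi_d)(x+q_1y)$ are within $\Lambda^{O(1)}H^{-|\iota|}$ of integers. Substitute $y=(z-x)/q_1$ and multiply by $q_1^d$. This proves the lemma with $q=q_1^dq_2$.
\end{proof}

\subsection{The inverse theorem}
Let $F_n$ be as in Theorem \ref{thm:A}(i). By \eqref{eq:H},
\begin{equation}\label{eq:H2}
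H_l\ge n^{\varepsilon(l-n)}H_n\quad(l\ge n),\qquad\text{and}\qquad H_n\ge8^n\quad\text{for large }n.
\end{equation}
A \emph{modulus} is an ideal $I=(q,c_1(t_1),\dots,c_m(t_m))$, given with its generators, where $q\ge1$ and the $c_i$ are monic with coefficients in $[0,q]$. It has \emph{size at most $r$} if $q\le2^r$ and $\deg c_i\le r$ for all $i$. Each $x\in R^k$ is congruent modulo $I$ to a unique \emph{reduced} vector $\bar x$, with coefficients in $[0,q)$ and degree less than $\deg c_i$ in each $t_i$. For $x\in V_n$, division with remainder modulo $q$ gives
\begin{equation}\label{eq:div}
x=\bar x+qy_0+\sum_{i=1}^mc_i(t_i)y_i,\qquad \bar x,y_0\in V_n,\quad y_i\in V_{n-\deg c_i},
\end{equation}
with $|y_i|<q$ for $i\ge1$, and consequently $|y_0|\lesssim|x|/q+nq$. A function $\varphi$ is \emph{$I$-periodic on $V_n$} if $\varphi(x)=\varphi(\bar x)$ for all $x\in V_n$. For $\beta\in\widehat G$ put
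$$
[\beta]_n=\max\big\{H_n^{|\gamma|}\|\beta_\gamma(t^j)\|:\gamma\in\Gamma,\ j\in\ZZ_{\ge0}^m,\ |j|\le|\gamma|n\big\}.
$$
Then $\|\varphi_\beta(x)\|\lesssim n^C[\beta]_n$ for $x\in F_n$.

\begin{theorem}\label{thm:inv}
Let $C_0$ be any sufficiently large integer. Let $s\ge2$, $r=s^{C_0}$ and $n\ge r^2$. If $|\hat\mu_n(\alpha)|\ge2^{-s}$, then there are a modulus $I=(q,\dots)$ of size at most $r$ and a decomposition $\alpha=\theta+\beta$ such that
$$
q\theta=0,\qquad\varphi_\theta\text{ is $I$-periodic on }V_{n-r},\qquad[\beta]_{n-r}\le n^{-\sqrt r}.
$$
\end{theorem}

\begin{proof}
Write $\varphi_\alpha$ as a polynomial on $V_n=\ZZ^{D_n}$. Each coefficient is a divisor of $d!$ times some $\alpha_\gamma(t^j)$, and it belongs to a monomial of degree $|\gamma|$. Every pair $(\gamma,j)$ with $|j|\le|\gamma|n$ occurs. Let $q\le2^{Cs}$ be $d!$ times the integer given by Lemma \ref{lem:W}. Let $\theta_\gamma(t^j)$ be a multiple of $1/q$ nearest to $\alpha_\gamma(t^j)$, and put $\beta=\alpha-\theta$. Then $[\beta]_n\le(2^sn)^C$, and by \eqref{eq:H2}
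$$
[\beta]_{n-r}\le(2^sn)^C(n/2)^{-\varepsilon r}\le n^{-\sqrt r}.
$$
Translation by $y\in[0,q)^{D_n}$ changes the uniform measure on $F_n$, and the function $e(\varphi_\beta)$ on $F_n$, by at most $(2^sn)^C/H_n$. Averaging over $y$ we get
$$
\hat\mu_n(\alpha)=\hat\mu_n(\beta)\,\EE_{x\in V_n/qV_n}e(\varphi_\theta(x))+O\big((2^sn)^C/H_n\big).
$$
So the complete sum has absolute value at least $2^{-s-1}$. Apply Proposition \ref{prop:T} to each $t_i$, and reduce the lower coefficients of the resulting polynomials $c_i$ modulo $q$. By \eqref{eq:div}, $\varphi_\theta$ is periodic on $V_{n-r}$ modulo $(q,c_1(t_1),\dots,c_m(t_m))$.
\end{proof}

\section{Maximal and variational theorem}

Let $\chi(u)=\min\{1,\max\{0,u-1\}\}$. For complex $|z|\le1$ put
$$
\Phi_2(z)=z\chi(4|z|),\qquad \Phi_s(z)=z\big(\chi(2^s|z|)-\chi(2^{s-1}|z|)\big)\quad(s\ge3).
$$
These functions are uniformly Lipschitz and their sum is $z$. Moreover $|\Phi_s|\le2^{2-s}$, and $\Phi_s(z)=0$ for $|z|\le2^{-s}$.

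\begin{theorem}\label{thm:crit}
Let $(\mu_n)$ be finitely supported probability measures on a countable abelian group $G$. Suppose that for each integer $s\ge2$ there are an integer $N_s\le2^{s^C}$, a probability measure $\sigma$, a Fej\'er sequence $(\nu_n)_{n\ge N_s}$, signed measures $(\omega_n)_{n\ge N_s}$, all of finite support, and numbers $\eta_n\ge0$ with $\sum_{n\ge N_s}\eta_n\le C2^{-s}$, such that for all $1<p\le2$:
\begin{enumerate}
\item[(a)] $\big\|\big(\sum_{n\ge N_s}|\omega_nf|^2\big)^{1/2}\big\|_p\le s^{C_p}\|f\|_p$;
\item[(b)] $\|(\mu_n-\sigma)\nu_n\|_1\le\eta_n$ for $n\ge N_s$;
\item[(c)] $|1-\hat\nu_n-\hat\omega_n|\le\eta_n$ wherever $|\hat\mu_n|\ge2^{-s}$, for $n\ge N_s$;
\item[(d)] $\sum_{1<n<N_s}|\Phi_s(\hat\mu_n)-\Phi_s(\hat\mu_{n-1})|\le s^C2^{-s}$ on $\widehat G$;
\item[(e)] $\|\sup_{n<N_s}|\mu_nf|\|_p\le s^{C_p}\|f\|_p$.
\end{enumerate}
Then \eqref{eq:goal} holds for all $1<p<\infty$, with a bound depending only on $p$, $\rho$ and the constants above.
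\end{theorem}

\subsection{$\ell^2$-theory}
Let $\Pi^s_n$ be the operator with multiplier $\Phi_s(\hat\mu_n)$, so that $\mu_n=\sum_s\Pi_n^s$. We claim that for $\rho>2$
\begin{equation}\label{eq:L2}
\|\calV_\rho(\Pi^s_nf)\|_2\lesssim s^C2^{-s}\|f\|_2.
\end{equation}
For $n<N_s$ we use \eqref{eq:RM}, repeating the last term to reach a dyadic length. There are $O(s^C)$ square functions. By Plancherel's theorem and (d), each has norm at most $s^C2^{-s}\|f\|_2$. For $n\ge N_s$, conditions (b), (c) and the Lipschitz property give
$$
\Phi_s(\hat\mu_n)=\Phi_s(\hat\sigma)\hat\nu_n+\Phi_s(\hat\mu_n)\hat\omega_n+O(\eta_n).
$$
In the first term $\Phi_s(\hat\sigma)$ is a fixed multiplier of size $O(2^{-s})$, so Lemma \ref{lem:F} applies. For the other two terms we bound $\calV_\rho$ by the $\ell^2$ norm in $n$, and use Plancherel's theorem and (a). This proves \eqref{eq:L2}. Summing over $s$ gives \eqref{eq:goal} for $p=2$.

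\subsection{$\ell^p$-theory}
Let $\mathcal Mf=\sup_n|\mu_nf|$, and suppose that $\mathcal M$ is bounded on $\ell^{p_0}$ for some $p_0\in(1,2]$. By positivity, the map $(f_n)\mapsto(\mu_nf_n)$ is bounded on $\ell^{p_0}(\ell^\infty)$. It is also bounded on $\ell^1(\ell^1)$, and hence on $\ell^{p_1}(\ell^2)$, where $2/p_1=1+1/p_0$. Fix $s$. For $n\ge N_s$ write
$$
\mu_n=\sigma\nu_n+(\mu_n-\sigma)\nu_n+\mu_n\omega_n+(\delta_0-\nu_n-\omega_n)\mu_n.
$$
By Lemma \ref{lem:F}, (b) and (a), the maximal functions of the first three terms have norm $O(s^C)$ on $\ell^{p_1}$. By (e), so does $\sup_{n<N_s}|\mu_nf|$.

In the last term expand $\mu_n=\sum_l\Pi^l_n$. The sum over $l\le s$ has a multiplier bounded by $1$ and supported where $|\hat\mu_n|\ge2^{-s}$. By (c) it contributes $O(2^{-s})$ to the norm of the maximal function on $\ell^2$. For $l>s$, with $h=\sup_n|\Pi_n^lf|$, we have
$$
\sup_{n\ge N_s}|(\delta_0-\nu_n-\omega_n)\Pi_n^lf|\le h+\sup_n\nu_nh+\Big(\sum_n|\Pi^l_n\omega_nf|^2\Big)^{1/2}.
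$$
By \eqref{eq:L2}, Lemma \ref{lem:F} and (a), the right side has $\ell^2$ norm $O(l^C2^{-l})\|f\|_2$. Thus the maximal function of the last term has norm $O(2^{-s/2})$ on $\ell^2$.

For a finite set $E\subset G$ and $0<\lambda<1$ we conclude that
$$
|\{\mathcal M\ind_E>\lambda\}|\lesssim\big(s^C\lambda^{-p_1}+2^{-s}\lambda^{-2}\big)|E|.
$$
Take $s=\lceil2\log_2(2/\lambda)\rceil$. Then $\mathcal M$ is of restricted weak type $(p,p)$ for all $p>p_1$, and by interpolation it is bounded on these $\ell^p$. Starting from $p_0=2$ and iterating, we reach every $p>1$.

Finally, linearize the variation by fixing a finite sequence $n_0(z)\le n_1(z)\le\dots$ at each $z\in G$. The map $f\mapsto(\mu_{n_{j+1}}f-\mu_{n_j}f)_j$ is bounded from $\ell^2$ to $\ell^2(\ell^{\rho_0})$ for all $\rho_0>2$, and from $\ell^p$ to $\ell^p(\ell^\infty)$ for all $p>1$. Complex interpolation gives \eqref{eq:goal}, and Theorem \ref{thm:crit} is proved.\qed

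\section{Finitely generated rings}

We verify the hypotheses of Theorem \ref{thm:crit} in case (i) of Theorem \ref{thm:A}.

\subsection{Approximating multipliers}
Let $I$ be a modulus of size at most $r$, and let $n\ge C_1r$ with $C_1$ a large constant. Let $\sigma_I$ be the law of $\calQ(b)$ for a uniformly random reduced vector $b$. For
$$
z=(x,y_0,y_1,\dots,y_m)\in W_n=V_n\times V_n\times\prod_{i=1}^mV_{n-\deg c_i}
$$
Newton's formula in the integer coordinates of $z$ gives
\begin{equation}\label{eq:Y}
Y(z):=\calQ\Big(x+qy_0+\sum_ic_i(t_i)y_i\Big)-\calQ(x)=\sum_{1\le|\iota|\le d}\binom z\iota g_\iota.
\end{equation}
The elements $g_\iota=\Delta^\iota Y(0)\in G$ do not depend on $n$, and $O(n^C)$ of them occur. Let $K_n$ be the largest power of two not exceeding $H_n/q$. Put $K_{n,\iota}=K_n^{|\iota|}$ if $\iota$ involves only coordinates of $W_n$, and $K_{n,\iota}=1$ otherwise. Denote the resulting Fej\'er sequence by $(\nu^I_n)$.

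\begin{lemma}\label{lem:I}
Let $I$ have size at most $r$, and let $l\ge n\ge C_1r$.
\begin{enumerate}
\item[(1)] For $x$ uniform in $F_n$, the law of $\calQ(\bar x)$ is within $2^{-n}$ of $\sigma_I$ in $\ell^1$.
\item[(2)] For $x\in F_n$ we have $\|\nu^I_l(\delta_{\calQ(x)}-\delta_{\calQ(\bar x)})\|_1\lesssim n^CH_n/H_l$.
\item[(3)] If $\varphi_\theta$ is $I$-periodic on $V_n$, then $1-\hat\nu_n^I(\theta+\beta)\lesssim n^C[\beta]_n$ for all $\beta\in\widehat G$.
\end{enumerate}
\end{lemma}

\begin{proof}
The law of $x$ modulo $q$ is within $O(D_nq/H_n)$ of the uniform measure on $V_n/qV_n$, and this group maps onto $(R/I)^k$. This gives (1). By \eqref{eq:div}, $\calQ(x)-\calQ(\bar x)=Y(z)$ for some $z\in W_n$ with $|z|\lesssim K_n$. So (2) follows from \eqref{eq:Y} and \eqref{eq:F2}.

In (3), $\theta\circ Y$ vanishes on $W_n$, so $\theta(g_\iota)=0$ whenever $K_{n,\iota}>1$. For such $\iota$, the $\gamma$-coordinate of $g_\iota$ is zero if $|\gamma|<|\iota|$. Otherwise it lies in $R_{|\gamma|n}$ and has coefficients $O(n^Cq^{|\gamma|})$. Hence $K_{n,\iota}\|\beta(g_\iota)\|\lesssim n^C[\beta]_n$, and we apply \eqref{eq:F1}.
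\end{proof}

We now fix $C_0$ in Theorem \ref{thm:inv}, large in terms of the constants that have appeared so far. Given $s\ge2$, we write $r=s^{C_0}$ and set $N_s=2^{5r^2}$.

\subsection{Large scales}
Let $J$ be the modulus with $q=(2^r)!$ in which each $c_i$ is the product of all members of $\calC_r$, with lower coefficients reduced modulo $q$. It has size at most $2^{4r^2}$, and it is contained in every modulus of size at most $r$. For $n\ge N_s$ put
$$
\sigma=\sigma_J,\qquad\nu_n=\nu^J_{n+r},\qquad\omega_n=\nu^J_{n-r}-\nu^J_{n+r},\qquad\eta_n=Cn^{-2}.
$$
Since $\omega_n$ is a sum of $2r$ consecutive differences, (a) follows from Lemma \ref{lem:F}. Condition (b) follows from Lemma \ref{lem:I}(1), (2) and \eqref{eq:H2}. Since $1-\hat\nu_n-\hat\omega_n=1-\hat\nu^J_{n-r}$, condition (c) follows from Theorem \ref{thm:inv} and Lemma \ref{lem:I}(3).

\subsection{Small scales}
To prove (d), fix $\alpha$ and let $n$ be the last index below $N_s$ with $|\hat\mu_n(\alpha)|\ge2^{-s}$. If there is none, or if $n<r^2$, then (d) is clear. Otherwise take $I,\theta,\beta$ from Theorem \ref{thm:inv}. By Lemma \ref{lem:I}(1),
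$$
|\hat\mu_l(\alpha)-\hat\sigma_I(\theta)|\lesssim2^{-l}+n^{C-\sqrt r}\qquad\text{for }C_1r\le l\le n-r.
$$
These indices contribute $O(2^{-s})$ to the sum in (d). There are $O(r)$ other nonzero terms, each of size $O(2^{-s})$. This proves (d).

For (e) we first separate the major arcs. Write $\nu^0_n$ for the sequence attached to the unit modulus $(1,1,\dots,1)$, for which $\bar x=0$.

\begin{lemma}\label{lem:arcs}
Let $s\ge2$, $r=s^{C_0}$ and $n\ge r^{m+3}$. There is a set $\Theta\subset\widehat G$ with $|\Theta|\le2^{r^{m+2}}$ such that each $\varphi_\theta$, $\theta\in\Theta$, is periodic on $V_{n-r}$ for some modulus of size at most $r$, and
$$
|\hat\mu_n(\alpha)|\,\Big|1-\sum_{\theta\in\Theta}\hat\nu^0_{n-r}(\alpha-\theta)\Big|\lesssim2^{-s}\qquad(\alpha\in\widehat G).
$$
\end{lemma}

\begin{proof}
Consider all $\theta$ such that, for some modulus $I=(q,\dots)$ of size at most $r$, we have $q\theta=0$ and $\varphi_\theta$ is $I$-periodic on $V_{n-r}$. Let $\Theta$ contain one such $\theta$ for each restriction $\varphi_\theta|_{V_{n-r}}$ that occurs. This restriction is determined by $I$ and by the $O(r^m)$ values $\theta_\gamma(t^j)$ with $|j|\le dmr$. The bound on $|\Theta|$ follows.

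If $\theta\ne\theta'$ are in $\Theta$, then by \eqref{eq:Y} we have $(\theta-\theta')(g_\iota)\ne0$ for some $\iota$ with $K_{n-r,\iota}>1$. Hence $\|(\theta-\theta')(g_\iota)\|\ge4^{-r}$. By \eqref{eq:F1}, for each $\alpha$ all but at most one of the terms $\hat\nu^0_{n-r}(\alpha-\theta)$ are at most $2^{-n}$. So their sum is at most $1+2^{-s}$, which suffices if $|\hat\mu_n(\alpha)|<2^{-s}$. Otherwise write $\alpha=\theta'+\beta$ by Theorem \ref{thm:inv}, and pick $\theta\in\Theta$ with $\varphi_{\theta'-\theta}=0$ on $V_{n-r}$. By Lemma \ref{lem:I}(3), $\hat\nu^0_{n-r}(\alpha-\theta)\ge1-2^{-s}$.
\end{proof}

Condition (e) follows by summing the next estimate over dyadic $N<N_s$.

\begin{proposition}\label{prop:small}
For $1<p\le2$ and $N\ge2$,
$$
\Big\|\sup_{N<n\le2N}|\mu_nf|\Big\|_p\lesssim(\log N)^{C_p}\|f\|_p.
$$
\end{proposition}

\begin{proof}
We may assume that $N$ is large. Let $E_n$, $N<n\le2N$, be disjoint finite sets with union $E$, and put $f_n=\mu_n^*\ind_{E_n}$, so that $0\le f_n\le1$. Let $\kappa\ge2$ be an integer. We claim that there is an integer $w\le(\log N)^{C_\kappa}$ such that
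\begin{equation}\label{eq:claim}
\|(\mu_{n_1}-\mu_N)(f_{n_2}\cdots f_{n_\kappa})\|_2\lesssim N^{-\kappa}|E|^{1/2}
\end{equation}
whenever $N<n_1<\dots<n_\kappa\le2N$ have gaps at least $w$.

Assume this for all exponents up to $\kappa$, with a common $w$. Let $S$ be a residue class modulo $w$, and put $\Sigma=\sum_{n\in S}f_n$. Since $f_n\le1$,
$$
\Sigma^\kappa\lesssim\Sigma^{\kappa-1}+\sum_{n_1<\dots<n_\kappa,\ n_i\in S}f_{n_1}\cdots f_{n_\kappa}.
$$
Sum over $G$. By \eqref{eq:claim} we may replace $f_{n_1}$ by $\mu_N^*\ind_{E_{n_1}}$ at a total cost $O(|E|)$. As $\sum_{n_1}\mu_N^*\ind_{E_{n_1}}\le1$, we obtain $\|\Sigma\|_\kappa^\kappa\lesssim|E|+\|\Sigma\|_{\kappa-1}^{\kappa-1}$. Since $\|\Sigma\|_1\le|E|$, induction gives $\|\Sigma\|_\kappa^\kappa\lesssim|E|$, and so $\|\sum_nf_n\|_\kappa\lesssim w|E|^{1/\kappa}$.

Now let $f\ge0$ have finite support, and let $E_n$ be the set where $n$ is the first index in $(N,2N]$ with $\mu_nf>\lambda$. Then
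$$
\lambda|E|\le\Big\langle f,\sum_nf_n\Big\rangle\lesssim w|E|^{1/\kappa}\|f\|_{\kappa/(\kappa-1)}.
$$
This is a weak type estimate at the exponent $\kappa/(\kappa-1)$. Taking $\kappa$ large and interpolating with $\ell^\infty$ gives the proposition.

It remains to prove \eqref{eq:claim}. Define
$$
s_2=\lceil\kappa\log_2N\rceil,\qquad r_i=s_i^{C_0},\qquad s_{i+1}=s_i+r_i^{m+2}\qquad(2\le i\le\kappa).
$$
All these numbers are bounded by a power of $\log N$. Let $\Theta_i$ be given by Lemma \ref{lem:arcs} for $s_i$ and $n_i$, and put
$$
h_i=\sum_{\theta\in\Theta_i}e(\theta)\,\nu^0_{n_i-r_i}\big(e(-\theta)f_{n_i}\big),
$$
where $e(\theta)$ denotes the character $z\mapsto e(\theta(z))$. Then $\|h_i\|_\infty\le2^{s_{i+1}-s_i}$, and by Plancherel's theorem $\|f_{n_i}-h_i\|_2\lesssim2^{-s_i}|E|^{1/2}$. Replacing $f_{n_2},\dots,f_{n_\kappa}$ by $h_2,\dots,h_\kappa$ in this order, we get
$$
\|f_{n_2}\cdots f_{n_\kappa}-h_2\cdots h_\kappa\|_2\lesssim2^{-s_2}|E|^{1/2}\le N^{-\kappa}|E|^{1/2}.
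$$
The product $h_2\cdots h_\kappa$ is a sum of at most $2^{s_{\kappa+1}}$ functions $e(\theta)U$. Here $\theta=\theta_2+\dots+\theta_\kappa$ with $\theta_i\in\Theta_i$, and $U$ is the product of the functions $\nu^0_{n_i-r_i}(e(-\theta_i)f_{n_i})$. Each of these factors is bounded by $1$ and has $\ell^2$ norm at most $|E|^{1/2}$. Suppose that $w\ge r_\kappa$, and let $l\in\{N,n_1\}$. By Lemma \ref{lem:I}(2) and \eqref{eq:H2}, translation by $\calQ(x)$ with $x\in F_l$ changes $U$ by $O(N^{C-\varepsilon(w-r_\kappa)}|E|^{1/2})$ in $\ell^2$. Hence
$$
\big\|\mu_l(e(\theta)U)-\hat\mu_l(\theta)e(\theta)U\big\|_2\lesssim N^{C-\varepsilon(w-r_\kappa)}|E|^{1/2}.
$$
Multiplying the corresponding generators of the moduli attached to the $\theta_i$, we see that $\varphi_\theta$ is periodic on $V_{n_1}$ for a modulus of size at most $\kappa r_\kappa$. So $|\hat\mu_{n_1}(\theta)-\hat\mu_N(\theta)|\le2^{1-N}$ by Lemma \ref{lem:I}(1). Altogether,
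$$
\|(\mu_{n_1}-\mu_N)(h_2\cdots h_\kappa)\|_2\lesssim2^{s_{\kappa+1}}\big(N^{C-\varepsilon(w-r_\kappa)}+2^{-N}\big)|E|^{1/2}.
$$
The choice $w=r_\kappa+s_{\kappa+1}$ proves \eqref{eq:claim} for large $N$.
\end{proof}

All hypotheses of Theorem \ref{thm:crit} are now verified. In view of Section \ref{sec:lift}, this proves Theorem \ref{thm:A} and the corresponding part of Theorem \ref{thm:C}.

\subsection{The growth of the heights}
Condition \eqref{eq:H} cannot be replaced by lacunarity.

\begin{proposition}\label{prop:fail}
Let $R=\ZZ[t]$, $k=1$, $\calP(x)=x^2$ and $H_n=b^n$ with an integer $b\ge2$. There is an action of $R$ for which $\sup_n|A^{\calP}_{F_n}f|$ is not of weak type $(p,p)$ for any $p<\infty$.
\end{proposition}

\begin{proof}
Let $g\in R$ act on $\RR$ as the translation by $\int_0^1g(t)\,dt$. For $x=\sum x_it^i$ uniform in $F_n$, the variable $\int_0^1x^2\,dt=\sum_{i,j}x_ix_j/(i+j+1)$ has mean
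$$
a_n=\tfrac13H_n(H_n+1)\sum_{i=0}^n(2i+1)^{-1}
$$
and variance $O(H_n^4\log(n+1))$. Put $w=CH_N^2\sqrt{\log N}$ and $f=\ind_{[-2w,2w]}$. By Chebyshev's inequality, $A^{\calP}_{F_n}f\ge1/2$ on $[-a_n-w,-a_n+w]$ for every $n\le N$. Since $a_{n+1}\ge3a_n$, the intervals with $a_n>2w$ are disjoint. For large $N$ their number is at least a constant multiple of $\log\log N$, which is unbounded.
\end{proof}

\section{Noetherian rings}

Let $R$ be a countable Noetherian ring, let $(F_n)$ be a F\o lner sequence in $V=R^k$, and fix $d$. For an ideal $J$ and $0\le j\le d$ put
$$
Z_j(J)=\big\{\alpha\in\widehat G:\Delta_u\Delta_{x_1}\cdots\Delta_{x_j}\varphi_\alpha=0\text{ for all }u\in JV,\ x_1,\dots,x_j\in V\big\}.
$$
These are closed subgroups of the compact group $\widehat G$, and $Z_d(J)=\widehat G$.

\begin{lemma}\label{lem:N}
Let $J$ have finite index, and let $1\le j\le d$ and $\delta>0$. There is an ideal $J'$ of finite index with the following property: for every compact set $K\subset Z_j(J)\setminus Z_{j-1}(J')$ we have $|\hat\mu_n|<\delta$ on $K$ for all large $n$.
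\end{lemma}

\begin{proof}
For $\alpha\in Z_j(J)$ the function $\Delta_u\Delta_{x_2}\cdots\Delta_{x_j}\varphi_\alpha$ is constant. Its value $B_\alpha(u,x_2,\dots,x_j)$ is a multi-additive form on $JV\times V^{j-1}$. For finite sets $S_1\subset JV$ and $S_2,\dots,S_j\subset V$, repeated use of van der Corput's inequality gives
$$
|\hat\mu_n(\alpha)|^{2^j}\le\EE_{y_i,y_i'\in S_i}\,e\big(B_\alpha(y_1-y_1',\dots,y_j-y_j')\big)+o(1)
$$
as $n\to\infty$, uniformly in $\alpha\in Z_j(J)$. The average on the right is continuous in $\alpha$. By compactness it suffices to find $J'$ such that $\alpha\in Z_{j-1}(J')$ whenever all these averages are at least $\eta=\delta^{2^j}$.

Fix such an $\alpha$. Let $S_1,\dots,S_j$, in this order, run through F\o lner sequences, and take limits along a nonprincipal ultrafilter. We obtain an invariant mean $\mathfrak m$ on $V$ such that, for $i=2$,
\begin{equation}\label{eq:mean}
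\mathfrak m_{x_j}\cdots\mathfrak m_{x_i}\,\ind\big[B_\alpha=0\text{ for all }u\in JV\text{ and }x_2,\dots,x_{i-1}\in V\big]\ge\eta.
\end{equation}
For $i=j+1$, \eqref{eq:mean} says that $\alpha\in Z_{j-1}(J)$. So it is enough to pass from $i$ to $i+1$, replacing $\eta$ by $\eta/2$ and $J$ by an ideal of finite index which depends only on $J$ and $\eta$.

The mean of a subgroup is the reciprocal of its index. Hence, for $(x_{i+1},\dots,x_j)$ in a set of iterated mean at least $\eta/2$, the admissible $x_i$ in \eqref{eq:mean} form a subgroup of index at most $2^r$, where $r=\lceil\log_2(2/\eta)\rceil$. For such a tuple consider the ideal
$$
\{a\in R:B_\alpha(au,x_2,\dots,x_j)=0\text{ for all }u\in JV\text{ and }x_2,\dots,x_i\in V\}.
$$
Let $t\in R$. Apply Lemma \ref{lem:K}, with constant filtrations, to a direct sum of copies of $JV$ indexed by $(x_2,\dots,x_{i-1})$, as in the proof of Proposition \ref{prop:T}. It shows that this ideal contains $c_*(t)$, where $c_*$ is the product of all members of $\calC_{Lr}$. So we may replace $J$ by $\mathfrak aJ$, where $\mathfrak a$ is generated by all $c_*(t)$, $t\in R$.

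Every element of $R/\mathfrak a$ is a root of the monic polynomial $c_*$, so every prime ideal of $R/\mathfrak a$ has finite index. This Noetherian ring is therefore Artinian with finite residue fields, and hence finite. Since $J$ is finitely generated, $\mathfrak aJ$ has finite index.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B} and the rest of Theorem \ref{thm:C}]
For each $s\ge2$ start from $J_{s,d}=R$, and use Lemma \ref{lem:N} with $\delta=2^{-s}$ to define $J_{s,d-1},\dots,J_{s,0}$ in turn. Put $Z_{s,j}=Z_j(J_{s,j})$. List the annihilator of $Z_{s,j}$ in $G$ as $g_1,g_2,\dots$, with repetitions allowed. Let $(\nu_l^{s,j})_l$ be the Fej\'er sequence with $K_{l,\iota}=2^l$ for $\iota\le l$ and $K_{l,\iota}=1$ otherwise. Its multipliers $\psi_l^{s,j}$ equal $1$ on $Z_{s,j}$ and decrease to $0$ elsewhere. In particular $\psi^{s,d}_l=1$.

Set $l_1=1$. We choose increasing sequences $(n_i)$ and $(l_i)$ alternately, imposing at step $i$ conditions for $2\le s\le i$ and $1\le j\le d$. Given $l_i$, let
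$$
K_{s,j}=\{\psi^{s,j-1}_{l_i}\le1-2^{-i}\}.
$$
This compact set misses $Z_{s,j-1}$. By Lemma \ref{lem:N} we can take $n_i$ so large that $|\hat\mu_{n_i}|<2^{-s}$ on $K_{s,j}\cap Z_{s,j}$. We also require that the uniform measure on $F_{n_i}$ be within $2^{-i}$ of uniform modulo $J_{s,0}V$. The compact set $K_{s,j}\cap\{|\hat\mu_{n_i}|\ge2^{-s}\}$ misses $Z_{s,j}$. By Dini's theorem, for $l_{i+1}$ large,
\begin{equation}\label{eq:sel}
\psi^{s,j}_{l_{i+1}}\big(1-\psi^{s,j-1}_{l_i}\big)\le2^{-i}\qquad\text{wherever }|\hat\mu_{n_i}|\ge2^{-s}.
\end{equation}
For each $s$ fix representatives $\bar x$ of the classes modulo $J_{s,0}V$. The elements $\calQ(x)-\calQ(\bar x)$ annihilate $Z_{s,0}$. So by \eqref{eq:F2} we can also arrange that
\begin{equation}\label{eq:sel2}
\|\nu^{s,0}_{l_{i+1}}(\delta_{\calQ(x)}-\delta_{\calQ(\bar x)})\|_1\le2^{-i}\qquad(x\in F_{n_i}).
\end{equation}

We apply Theorem \ref{thm:crit} to $(\mu_{n_i})_i$ with $N_s=s$ and $\eta_i=(d+1)2^{-i}$. Conditions (d) and (e) are then trivial. Let $\sigma$ be the law of $\calQ(b)$ for a uniformly random representative $b$, and set
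$$
\tau^j_i=\nu^{s,j}_{l_{i+1}}\cdots\nu^{s,d}_{l_{i+1}},\qquad\nu_i=\tau_i^0,\qquad
\omega_i=\sum_{j=1}^d\tau_i^j\big(\nu^{s,j-1}_{l_i}-\nu^{s,j-1}_{l_{i+1}}\big).
$$
Then $(\nu_i)$ is a Fej\'er sequence, and (b) follows from \eqref{eq:sel2} and the choice of $n_i$. The $j$th summand of $\omega_i$ is a difference of consecutive terms of the Fej\'er sequence
$$
\dots,\quad\tau^j_i\nu^{s,j-1}_{l_i},\quad\tau^j_i\nu^{s,j-1}_{l_{i+1}},\quad\tau^j_{i+1}\nu^{s,j-1}_{l_{i+1}},\quad\dots,
$$
so (a) follows from Lemma \ref{lem:F}. By telescoping,
$$
1-\hat\nu_i-\hat\omega_i=\sum_{j=1}^d\hat\tau_i^j\big(1-\psi^{s,j-1}_{l_i}\big),
$$
and \eqref{eq:sel} gives (c). Thus \eqref{eq:goal} holds along $(n_i)$ for the given degree $d$. It persists along further subsequences, so a diagonal choice over $d=1,2,\dots$ completes the proof.
\end{proof}

\end{document}
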